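\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{maincorollary}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\gS}{\mathsf{S}}
\newcommand{\gR}{\mathsf{R}}
\newcommand{\gH}{\mathsf{H}}
\newcommand{\gK}{\mathsf{K}}
\newcommand{\gL}{\mathsf{L}}
\newcommand{\gZ}{\mathsf{Z}}
\DeclareMathOperator{\Ric}{Ric}

\title[Torus symmetry of rank five]{Sharp results on torus symmetry of rank five in positive sectional and second intermediate Ricci curvature}
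\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kennard, Wiemeler, and Wilking proved that a closed, even-dimensional, positively curved manifold has positive Euler characteristic if its isometry group has rank at least five. We prove that positive second intermediate Ricci curvature suffices. Under this curvature assumption, rank five is optimal. For positive sectional curvature, we extend their classification of the fixed-point components of a five-torus to all of its three-dimensional subtori. This gives the optimal rank, again five, in the rational classification of positively curved manifolds with torus symmetry and vanishing odd Betti numbers.
\end{abstract}
\maketitle

Hopf conjectured in the 1930s that closed, even-dimensional manifolds of positive sectional curvature have positive Euler characteristic. A counterexample has recently been announced \cite{GFL}, but the conjecture is true in the presence of a small amount of symmetry. The first theorem in which this amount does not depend on the dimension is due to Kennard, Wiemeler, and Wilking \cite{KWW}. They showed that the fixed-point components of a $\gT^5$-action on an orientable, positively curved manifold are rational spheres or projective spaces, and they deduced the conjecture for isometry groups of rank at least five. Nienhaus \cite{Nie} lowered the rank to four. Nienhaus and Wulle \cite{NW} lowered it to three, at the price of allowing fixed-point components with the rational cohomology of $\Sph^2\times\HP^m$.

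Much less is known under the next weakest curvature condition. A manifold of dimension at least three has \emph{positive second intermediate Ricci curvature}, written $\Ric_2>0$, if $\sec(x,y_1)+\sec(x,y_2)>0$ for all orthonormal vectors $x,y_1,y_2$. Kennard, Mouill\'e, and Nienhaus \cite{KMN} proved that $\Ric_2>0$ and $\gT^{10}$-symmetry imply positive Euler characteristic in dimensions divisible by four. Douthitt, Kennard, and Komissar \cite{DKK} improved this to $\gT^9$ in the same dimensions. They conjectured that $\gT^7$ suffices in all even dimensions \cite[Conjecture 4.5]{DKK}, and they raised the question of whether rank six or five is enough.

Our first main result concerns the fixed-point set under this curvature condition.

\begin{main}\label{thm:A}
Let $\gT^d$ act effectively by isometries on a connected, closed, even-dimensional manifold with $\Ric_2>0$.
\begin{enumerate}
\item[a)] If $d\ge4$, then every fixed-point component has vanishing odd Betti numbers. The same holds for $d=3$, provided no fixed-point component is a surface with $b_1>0$.
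\item[b)] If $d\ge5$, then the fixed-point set is not empty.
\end{enumerate}
\end{main}

In positive sectional curvature, the proviso in a) is automatic and fixed points exist by Berger's theorem, so a) contains the Hopf conjecture with $\gT^3$-symmetry. For $\Ric_2>0$, the known substitute for Berger's theorem only gives a fixed point of a subtorus of codimension two \cite{Mou}. Since a manifold and the fixed-point set of a torus have the same Euler characteristic, we obtain the following.

\begin{maincorollary}\label{cor:B}
A connected, closed, even-dimensional manifold with $\Ric_2>0$ whose isometry group has rank at least five has positive Euler characteristic.
\end{maincorollary}

This strengthens \cite[Corollary B]{KWW}, proves the conjecture in \cite{DKK}, and answers the question asked there. The rank is optimal, because $\Sph^7\times\Sph^7$ admits a $\gT^4$-invariant metric with $\Ric_2>0$ (see \cite{DDGR} and the introduction of \cite{KMN}). In rank four, Theorem~\ref{thm:A} still gives $\chi\ge0$.

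Our second main result returns to positive sectional curvature. It has the hypotheses of \cite[Theorem A]{KWW}, and it extends the conclusion from the fixed-point set to the whole two-skeleton of the action.

\begin{main}\label{thm:C}
Let $\gT^5$ act effectively by isometries on a connected, closed, orientable manifold of positive sectional curvature. Then every fixed-point component of every subtorus of dimension at least three has the rational cohomology ring of $\Sph^m$, $\CP^m$, or $\HP^m$ for some $m$.
\end{main}

Nienhaus and Wulle ask whether $\Sph^2\times\HP^m$ can occur in their theorem. Theorem~\ref{thm:C} says that it cannot if the isometry group has rank at least five. We do not settle this question in ranks three and four. However, Theorem~\ref{thm:C} is exactly what is needed to apply a recognition theorem of Nienhaus (Theorem~\ref{thm:known} c) below).

\begin{maincorollary}\label{cor:D}
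Let $M^n$ be a connected, closed, orientable, even-dimensional manifold with positive sectional curvature and vanishing odd Betti numbers. If $\gT^5$ acts effectively by isometries, then $M$ has the rational cohomology of $\Sph^n$, $\CP^{n/2}$, or $\HP^{n/4}$.
\end{maincorollary}

This was known for $\gT^7$ by \cite[Corollary D]{KWW} and for $\gT^6$ by \cite{Nie}. Here too the rank is optimal, as the Cayley plane and the $24$-dimensional Wallach flag manifold have $\gT^4$-symmetry.

Finally, we refine the theorem of Nienhaus and Wulle in rank three. The following was proved for $\gT^5$ in \cite[Section 3.3]{KWW}.

\begin{main}\label{thm:E}
Let $\gT^3$ act effectively by isometries on a connected, closed, orientable, even-dimensional manifold of positive sectional curvature. If a fixed-point component of positive dimension is a rational homology sphere, then it is homeomorphic to a sphere.
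\end{main}

Two earlier ideas are used throughout. One is the reduction to connected isotropy groups from \cite{KWW}. The other is the method of \cite{NW}: the Sylvester--Gallai theorem provides two transversely intersecting submanifolds, the localization formula provides a second fixed-point component, and a characteristic class computes enough of the weights there to contradict Frankel's theorem. Lemmas~\ref{lem:c1} and~\ref{lem:p1} are versions of their argument.

For $\Ric_2>0$, this method says nothing about fixed surfaces of positive genus or about the existence of fixed points. We rule out the surfaces by extending an equivariant class along one weight and restricting it along another. In a minimal action without fixed points, we then show that the smallest orbits are isolated two-tori, and that the submanifolds joining them form an impossible configuration. For Theorem~\ref{thm:C}, the new point is a property of equivariant classes of square zero that survives the reduction to connected isotropy groups.

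Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:odd} proves part a) of Theorem~\ref{thm:A}, and Section~\ref{sec:fixed} proves part b). Section~\ref{sec:sec} depends only on Section~\ref{sec:prelim} and contains the proofs of Theorem~\ref{thm:C}, Corollary~\ref{cor:D}, and Theorem~\ref{thm:E}.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, manifolds are closed and connected, actions are isometric, and cohomology has rational coefficients. We write $\Ric_1>0$ for positive sectional curvature.

A totally geodesic submanifold of dimension at least three inherits $\Ric_2>0$. It therefore has positive Ricci curvature and finite fundamental group. If a torus acts effectively on a manifold with finite fundamental group, then a torus of the same rank acts effectively on the universal cover, and fixed-point sets of subtori lift to fixed-point sets of subtori. Fixed-point components of tori are totally geodesic and have even codimension, and they are orientable if the ambient manifold is.

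\subsection{Results from positive curvature}
The first result is due to Wilking \cite[Theorem 2.1 and Remark 2.4]{Wil}.

\begin{theorem}[Connectedness Lemma]\label{thm:CL}
Let $N$ have $\Ric_k>0$ with $k\in\{1,2\}$. Let $A,B\subseteq N$ be totally geodesic, embedded submanifolds with $\dim A\le\dim B$, and put $e=\dim A+\dim B-\dim N$. If $e\ge k-1$, then $A\cap B$ is not empty and the inclusion $A\cap B\to A$ is $(e-k+1)$-connected. In particular, $A\cap B$ is connected if $e\ge k$.
\end{theorem}

The next result is due to Berger and Sugahara for $k=1$ (see \cite[Section 1]{KWW}) and to Mouill\'e \cite[Proposition E]{Mou} for $k=2$.

\begin{theorem}[Isotropy Rank Lemma]\label{thm:rank}
If $\gT^d$ acts on a manifold with $\Ric_k>0$, where $k\in\{1,2\}$ and $d>k$, then a subtorus of codimension $k$ has a fixed point. If $k=1$ and the dimension is even, then every torus action has a fixed point.
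\end{theorem}

The following results are needed only in Section~\ref{sec:sec}. We call a manifold \emph{standard} if it has the rational cohomology ring of $\Sph^m$, $\CP^m$, or $\HP^m$ for some $m$.

\begin{theorem}\label{thm:known}
Let $\gT^d$ act effectively on an orientable manifold $M$.
\begin{enumerate}
\item[a)] \cite[Theorem A]{Nie} If $\sec>0$ and $d\ge4$, then every fixed-point component is standard.
\item[b)] \cite[Theorem B]{NW} If $\sec>0$ and $d=3$, then every fixed-point component is standard or has the rational cohomology ring of $\Sph^h\times\HP^m$ with $h\in\{2,3\}$ and $m\ge1$.
\item[c)] \cite[Theorem C]{Nie} If $M$ has even dimension and vanishing odd Betti numbers, if $d\ge5$, and if all fixed-point components of subtori of codimension two are standard, then $M$ is standard.
\end{enumerate}
\end{theorem}

The case $h=3$ does not appear in the list in \cite{NW}. We allow it, so that in odd dimensions we rely only on the four-periodicity proved there.

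\subsection{Weights and splittings}
Let a torus $\gT$ of dimension $d$ act effectively on $M$, and let $P$ be a fixed-point component. The \emph{weights at $P$} are the non-zero weights of the isotropy representation. We view them as elements of the character lattice $\Lambda=H^2(B\gT;\Z)$, and we count them up to sign and without multiplicity. They span $\Lambda\otimes\Q$.

We say that the weights are \emph{unimodular} if any $d$ linearly independent weights form a basis of $\Lambda$. Equivalently, all isotropy groups of the representation are connected \cite[Sections 1 and 2]{KWW}. Unimodular weights are pairwise linearly independent, and they are non-zero and pairwise distinct modulo two. Hence a plane contains at most three of them. If $d=3$, there are at most six in total \cite[Theorem G]{KWW}.

If $d$ independent weights at $P$ do not form a basis, then the intersection $\Gamma$ of their kernels is finite and non-trivial. The component of $M^\Gamma$ containing $P$ then has smaller dimension than $M$, and $\gT/\Gamma$ acts effectively on it. We call it the \emph{reduction} defined by these weights. Its dimension has the same parity as $\dim P$ and $\dim M$.

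For a subspace $W\subseteq\Lambda\otimes\Q$, let $M_W$ be the fixed-point component at $P$ of the largest subtorus on which $W$ vanishes. Along $P$, its tangent space is the sum of $TP$ and the weight spaces of the weights in $W$.

\begin{definition}
Let $U\subseteq W$ be subspaces spanned by weights at $P$ with $\dim W/U=2$. Suppose that the weights in $W\setminus U$ determine exactly two lines $W_1/U$ and $W_2/U$ in $W/U$. Put $F=M_U$, $A=M_{W_1}$, $B=M_{W_2}$, and $N=M_W$, ordered so that $\dim A\le\dim B$. We call $(A,B,N)$ a \emph{splitting at $F$}.
\end{definition}

The following is a variant of the $\gS^1$-splitting theorem of \cite{KWW}, with the proof from \cite{NW}.

\begin{lemma}\label{lem:split}
Let $U$ be spanned by weights at $P$, and let $F=M_U$ have dimension $f$.
\begin{enumerate}
\item[a)] If $U$ has codimension at least three, then there is a splitting at $F$.
\item[b)] Suppose $M$ has $\Ric_k>0$ with $k\in\{1,2\}$ and $f\ge k$. For any splitting at $F$, we have $A\cap B=F$. For every subtorus $\gK\subseteq\gT$, the restriction $H^i_{\gK}(A)\to H^i_{\gK}(F)$ is bijective for $i\le f-k$ and injective for $i=f-k+1$.
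\end{enumerate}
\end{lemma}

\begin{proof}
The weights outside $U$ define a finite, non-collinear set of points in the projective space of $(\Lambda\otimes\Q)/U$. By the Sylvester--Gallai theorem, some line contains exactly two of them. This proves a). For b), note that $A$ and $B$ meet transversely in $N$ along $F$. By Theorem~\ref{thm:CL}, $A\cap B=F$ and the inclusion $F\to A$ is $(f-k+1)$-connected. The induced map of Borel constructions has the same connectivity.
\end{proof}

\subsection{Equivariant cohomology}
Let a circle $\gS$ act on a manifold $A$, and let $t$ generate $H^2(B\gS)$. We use the exact Gysin sequence
\[
H^{i-2}_{\gS}(A)\stackrel{t}{\longrightarrow}H^i_{\gS}(A)\longrightarrow H^i(A).
\]
We also use the localization theorem, by which $H^i_{\gS}(A)\to H^i_{\gS}(A^{\gS})$ is bijective for $i>\dim A$. Finally, we need the following consequence of the integration formula in \cite{AB}.

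\begin{lemma}\label{lem:second}
Suppose $A$ is orientable and $F$ is a component of $A^{\gS}$ of dimension $f<\dim A$. If $w\in H^f_{\gS}(A)$ restricts to a non-zero element of $H^f(F)\subseteq H^*(F)[t]$, then $w$ restricts non-trivially to some other component of $A^{\gS}$.
\end{lemma}

\begin{proof}
The equivariant integral of $w$ over $A$ vanishes for degree reasons. It is the sum of the terms $\int_Cw|_C/e_C$, where $C$ runs over the fixed-point components and $e_C$ is the equivariant Euler class of the normal bundle. The term for $C=F$ is a non-zero multiple of $t^{(f-\dim A)/2}$.
\end{proof}

\section{Proof of the first part of Theorem~\ref{thm:A}}\label{sec:odd}

We need two lemmas. In both, a torus $\gT$ of dimension at least three acts effectively on an orientable, even-dimensional manifold $M$ with $\Ric_2>0$.

\begin{lemma}\label{lem:c1}
Let $F$ be a fixed-point component with $\dim F\ge4$, with $H^{odd}(F)\ne0$, and with unimodular weights. Then there is a fixed-point component $C$ with $H^{odd}(C)\neq0$ whose weights are not unimodular.
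\end{lemma}

\begin{lemma}[Surface Lemma]\label{lem:surface}
Let $P$ be a two-dimensional fixed-point component, and let $\lambda$ be a weight at $P$. If there is a splitting at $M_{\Q\lambda}$, then $b_1(P)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:A} a)]
Fix $d$, and let $M$ be a counterexample of minimal dimension. The hypotheses pass to the universal cover and to reductions. Since finite coverings induce injections in rational cohomology, we may assume that $M$ is simply connected.

By minimality, the weights are unimodular at every fixed-point component with non-zero odd cohomology. By Lemma~\ref{lem:c1}, all these components are surfaces. For $d=3$, this contradicts the hypothesis. For $d\ge4$, it contradicts Lemma~\ref{lem:surface}, because the required splitting exists by Lemma~\ref{lem:split} a).
\end{proof}

\subsection{Components of dimension at least four}
We prove Lemma~\ref{lem:c1}. Nienhaus and Wulle report that their theorem was first proved using a first Chern class and the reduction to connected isotropy groups (see the introduction of \cite{NW}). We take the same approach, with one degree less of connectivity.

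Put $f=\dim F$, and choose a splitting $(A,B,N)$ at $F$. By unimodularity, there is a single weight $\alpha$ tangent to $A$ and a single weight $\beta$ tangent to $B$. Let $a\le b$ be their complex multiplicities. Extend $\alpha,\beta$ to a basis of $\Lambda$, and let $\gS$ and $\gR$ be the circles dual to $\alpha$ and $\beta$. Then $B$ is a component of $N^{\gS}$, and the components of $A^{\gS}$ are components of $M^{\gT}$. The circle $\gR$ fixes $A$ and acts with weight one on the normal bundle $\nu$ of $A$ in $N$. This makes $\nu$ a complex $\gT$-vector bundle of rank $b$.

Since $F$ is orientable with finite fundamental group, $H^1(F)=H^{f-1}(F)=0$. Let $z\in H^*(F)$ be a non-zero class of the largest possible odd degree, and choose $z'$ with $0\ne zz'\in H^f(F)$. Both classes have degree at most $f-3$. By Lemma~\ref{lem:split} b), they extend to classes $\bar z,\bar z'\in H^*_{\gS}(A)$. Applying Lemma~\ref{lem:second} to $\bar z\bar z'$, we find a component $C\ne F$ of $A^{\gS}$ with $\bar z|_C\ne0$. In particular, $H^{odd}(C)\ne0$ and $\dim C\ge2$.

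Let $c\in H^2_{\gS}(A)$ be the equivariant first Chern class of $\nu$. As $\gS$ acts trivially on $\nu|_F$, we have $c|_F\in H^2(F)$. So $c\bar z$ restricts to zero on $F$ by the choice of $z$. Its degree is at most $f-1$, and hence $c\bar z=0$.

The weights of $\nu|_C$, listed with multiplicity, have the form $\beta+r_j\alpha$ with integers $r_1,\dots,r_b$. The class
\[
c|_C=\Bigl(\sum_jr_j\Bigr)t+c_1(\nu|_C)\in H^*(C)[t]
\]
annihilates the non-zero class $\bar z|_C$. Therefore $\sum r_j=0$.

Suppose all $r_j$ vanish. Then the component $B'$ of $N^{\gS}$ containing $C$ has dimension $\dim C+2b$, and
\[
\dim B+\dim B'-\dim N=\dim C+2(b-a)\ge2.
\]
By Theorem~\ref{thm:CL}, $B'$ meets $B$. Thus $B'=B$ and $C\subseteq A\cap B=F$, a contradiction. It follows that $r_i\ge1$ and $r_j\le-1$ for some $i$ and $j$. The weights $\beta+r_i\alpha$ and $\beta+r_j\alpha$ are then independent but not part of a basis of $\Lambda$. \qed

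\subsection{Surfaces}
We prove Lemma~\ref{lem:surface}. Put $Y=M_{\Q\lambda}$. This manifold is orientable of even dimension $y\ge4$, so $H^i(Y)=0$ for all odd $i\ge y-1$. The circle $\gL=\gT/(\ker\lambda)_0$ acts on $Y$, and $P$ is a component of $Y^{\gL}$.

Assume $b_1(P)>0$. By the localization theorem, there is a class $z\in H^i_{\gL}(Y)$ of odd degree with $z|_P\ne0$. Choose $i$ minimal. Then $z$ is not divisible by $t$, so the Gysin sequence gives $H^i(Y)\ne0$. Hence $i\le y-3$.

Pull $z$ back to $H^i_{\gT}(Y)$. If $(A,B,N)$ is a splitting at $Y$, then by Lemma~\ref{lem:split} b) this class extends to $\bar z\in H^i_{\gT}(A)$. Since $P$ is a surface,
\begin{equation}\label{eq:theta}
\bar z|_P=\theta\,\lambda^{(i-1)/2}\quad\text{with}\quad 0\ne\theta\in H^1(P).
\end{equation}

Now choose a weight $\mu\notin\Q\lambda$ at $P$ that is tangent to $A$. Put $\gK=(\ker\mu)_0$ and $Y'=M_{\Q\mu}\subseteq A$. Then $\dim Y'\ge4$, so $H^1(Y')=0$. Since $\gK$ acts trivially on $Y'$, the image of $\bar z$ in $H^*_{\gK}(Y')$ lies in $H^{\ge3}(Y')\otimes H^*(B\gK)$. Its image in $H^*_{\gK}(P)$ therefore vanishes. This contradicts \eqref{eq:theta}, because $\lambda$ is non-trivial on $\gK$. \qed

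\section{Proof of the second part of Theorem~\ref{thm:A}}\label{sec:fixed}

By part a), a fixed-point component of a subtorus of dimension at least four has positive Euler characteristic, so it contains a fixed point of the whole torus. In particular, it suffices to treat $d=5$.

Throughout this section, we assume that $\gT=\gT^5$ acts effectively and without fixed points on an even-dimensional manifold $M$ with $\Ric_2>0$, and that $\dim M$ is minimal with this property. Passing to the universal cover, we may assume that $M$ is orientable. By the previous paragraph, all isotropy groups have dimension at most three.

\subsection{Vertices, edges, and faces}

\begin{lemma}\label{lem:vertices}
All isotropy groups are connected. Some isotropy group has dimension three, and each fixed-point component of such a group is a single two-dimensional orbit.
\end{lemma}

\begin{proof}
Suppose some isotropy group is disconnected, and choose one of minimal dimension. If its dimension were positive, its identity component would act non-trivially on an irreducible summand of the slice representation. The kernel of this summand would be a disconnected isotropy group of smaller dimension (compare \cite[Section 1]{KWW}). Hence some point $q$ has finite, non-trivial isotropy group. Let $g\ne1$ be an element of it. Since $g$ preserves the orientation, the component of $M^g$ through $q$ has even dimension. The torus acts on it with finite kernel and without fixed points, contrary to the minimality of $\dim M$.

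By Theorem~\ref{thm:rank}, there is an isotropy group $\gH$ of dimension three. Every point of $M^{\gH}$ has isotropy group exactly $\gH$. So the weights of $\gH$ are unimodular at every component $F$ of $M^{\gH}$, and $\gT/\gH$ acts freely on $F$. In particular, $\chi(F)=0$ and $H^{odd}(F)\ne0$. Lemma~\ref{lem:c1}, applied to the action of $\gH$, now shows that $\dim F=2$.
\end{proof}

We call these finitely many orbits \emph{vertices}. The weights at a vertex are those of its isotropy group. Each weight $\lambda$ at a vertex determines an \emph{edge} $M_{\Q\lambda}$, and each plane $W$ spanned by weights determines a \emph{face} $M_W$. This terminology is modeled on the graphs in \cite{GW} and \cite[Section 5]{KWW}.

The kernel of the action on an edge $Y$ is a two-torus $\gK_Y$, and $\gT/\gK_Y$ acts freely on the complement of the vertices in $Y$. At each of these vertices, exactly one weight is tangent to $Y$. Its complex multiplicity $m(Y)$ is given by $\dim Y=2+2m(Y)$. Since $\chi(Y)=0$ and $Y$ is orientable with $b_1(Y)=0$, the dimension of $Y$ is not four. Thus
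\[
m(Y)\ge2.
\]

The kernel of the action on a face $N$ is a circle. We write $\dim N=2+2m(N)$. Each vertex in $N$ lies on two or three edges contained in $N$, and their multiplicities add up to $m(N)$. If there are two, we call the vertex \emph{ordinary for $N$}.

\begin{lemma}\label{lem:three}
Each edge $Y$ lies in exactly three faces. Each vertex in $Y$ is ordinary for at least one of them.
\end{lemma}

\begin{proof}
Let $P\subseteq Y$ be a vertex, and let $\lambda$ be the weight of $Y$ at $P$. The faces containing $Y$ correspond to the planes spanned by $\lambda$ and another weight. There are at least two such planes, since the weights span a space of dimension three. There are at most three, since the weights modulo $\lambda$ are unimodular of rank two. If there were exactly two, they would define a splitting at $Y$. This is excluded by Lemma~\ref{lem:surface}, as $P$ is a two-torus. Finally, if each of the three planes contained three weights, there would be seven weights at $P$, whereas there are at most six.
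\end{proof}

\begin{lemma}\label{lem:meet}
Distinct edges $Y$ and $Y'$ in a face $N$ satisfy $m(Y)+m(Y')\le m(N)$. If equality holds, then $Y\cap Y'$ is a single vertex.
\end{lemma}

\begin{proof}
Suppose $m(Y)+m(Y')\ge m(N)$. Then $e=\dim Y+\dim Y'-\dim N\ge2$. By Theorem~\ref{thm:CL}, $Y\cap Y'$ is non-empty and connected, and its dimension is at least $e$. Since $Y\ne Y'$, we have $\gK_Y\ne\gK_{Y'}$. So all points of $Y\cap Y'$ have three-dimensional isotropy group. Hence $Y\cap Y'$ is a vertex and $e=2$.
\end{proof}

\begin{lemma}\label{lem:stokes}
Let $Y$ be an edge with vertices $P_1,\dots,P_s$. For $g\in H^2_{\gT/\gK_Y}(Y)$, let $g_i\in\Q$ be the value of $g|_{P_i}$ on a generator of the integral lattice of the isotropy circle of $P_i$ in $\gT/\gK_Y$. Then, for suitable signs,
\[
\sum_{i=1}^s\pm\, g_i^{\,m(Y)-1}=0.
\]
In particular $s\ge2$, and if $s=2$, then the two vertices have the same isotropy group.
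\end{lemma}

\begin{proof}
Put $m=m(Y)$. Remove invariant open tubular neighborhoods of the vertices from $Y$, and divide by the free action of $\gT/\gK_Y$. The result is a compact, orientable manifold of dimension $2m-1$ with boundary, and $g$ defines a cohomology class on it. Each isotropy circle acts on the slice $\mathbb C^m$ by scalar multiplication. So the boundary consists of $s$ copies of $\CP^{m-1}$, and $g$ restricts on the $i$-th copy to $g_i$ times an integral generator. The formula says that $g^{m-1}$ evaluates to zero on the boundary.

For the last statement, let $g$ run over the characters of $\gT/\gK_Y$, and use $m\ge2$.
\end{proof}

\subsection{An edge of minimal multiplicity}
Let $A$ be an edge for which $a=m(A)$ is as small as possible.

\medskip\noindent
{\bf Claim 1.} No face $N$ has $m(N)=2a$.
\medskip

Suppose $N$ is such a face. By the choice of $a$, every vertex in $N$ is ordinary for $N$, and every edge in $N$ has multiplicity $a$. By Lemma~\ref{lem:meet}, any two edges in $N$ meet in exactly one vertex. So for each edge $Y\subseteq N$, the map $Y'\mapsto Y\cap Y'$ is a bijection from the other edges in $N$ to the vertices in $Y$.

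Let $\gZ$ be the circle that fixes $N$. For each edge $Y\subseteq N$, choose a generator $X_Y$ of the integral lattice of the circle $\gK_Y/\gZ\subseteq\gT/\gZ$. At a vertex $Y\cap Y'$, the isotropy group in $\gT/\gZ$ is a two-torus, and the two weights form a basis of its character lattice. Up to sign and order, $X_Y,X_{Y'}$ is the dual basis. Hence, in the integral lattice of $\gT/\gZ$,
\begin{equation}\label{eq:mod2}
X_Y\not\equiv X_{Y'}\bmod 2\quad\text{for }Y\ne Y'.
\end{equation}

Fix $Y$, and give its normal bundle $\nu$ in $N$ the complex structure for which $X_Y$ acts with weight one. Let $c\in H^2_{\gT/\gZ}(Y)$ be the equivariant first Chern class of $\nu$. At the vertex $Y\cap Y'$, the class $c$ takes the value $a$ on $X_Y$. It takes the value $0$ on $X_{Y'}$, because $\nu$ is tangent to $Y'$ there. For a character $\ell$ of $\gT/\gZ$, put
\[
g=\ell-\frac{\ell(X_Y)}{a}\,c.
\]
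Since the circle $\gK_Y/\gZ$ acts trivially on $Y$ and $g$ vanishes on $X_Y$, the K\"unneth formula shows that $g$ comes from $H^2_{\gT/\gK_Y}(Y)$. At the vertex $Y\cap Y'$, the image of $X_{Y'}$ generates the lattice of the isotropy circle in $\gT/\gK_Y$, and $g$ takes the integer value $\ell(X_{Y'})$ on it. Lemma~\ref{lem:stokes} gives
\[
\sum_{Y'\ne Y}\pm\,\ell(X_{Y'})^{a-1}=0.
\]
As $a\ge2$ and $\ell$ is arbitrary, $\sum_{Y'\ne Y}X_{Y'}\equiv0\bmod2$. In other words, each $X_Y$ is congruent modulo two to the sum of the $X_{Y'}$ over all edges $Y'$ in $N$. This contradicts \eqref{eq:mod2} and proves Claim 1.

\medskip\noindent
{\bf Claim 2.} Let $N\supseteq A$ be a face, let $F\subseteq A$ be a vertex that is ordinary for $N$, and let $B\ne A$ be the other edge in $N$ through $F$. Then $m(B)=2a$. Every other vertex $C\subseteq A$ lies on exactly two edges in $N$ besides $A$. Both have multiplicity $a$, and both meet $B$.
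\medskip

We have $m(N)=a+m(B)$, so $m(B)>a$ by Claim 1. By Lemma~\ref{lem:meet}, $A\cap B=F$. So an edge $D\ne A$ in $N$ through $C$ is distinct from $B$, and the same lemma gives $m(D)\le a$. By the choice of $a$, equality holds, and so $D$ meets $B$. There are at most two such edges $D$, and their multiplicities add up to $m(B)>a$. This proves Claim 2.

\medskip
By Claim 2, each of the three faces containing $A$ has at most one ordinary vertex in $A$. By Lemma~\ref{lem:three}, $A$ contains at most three vertices. By Lemma~\ref{lem:stokes}, it contains at least two.

\smallskip
\emph{Case 1.} Suppose $A$ contains exactly two vertices, $F$ and $C$. By Lemma~\ref{lem:stokes}, they have the same isotropy group $\gH$. Choose a face $N\supseteq A$ for which $F$ is ordinary, let $\gZ$ be the circle fixing $N$, and let $B$ be as in Claim 2. The weights $\alpha$ of $A$ and $\beta$ of $B$ at $F$ form a basis of the character lattice of $\gH/\gZ$. Let $\sigma\in\gH/\gZ$ be the involution with $\alpha(\sigma)=-1$ and $\beta(\sigma)=1$. Then $B$ is a component of $N^\sigma$.

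The representation of $\gK_A=\ker\alpha$ on the normal space of $A$ in $N$ does not depend on the point. So by Claim 2 and unimodularity, the weights at $C$ tangent to $N$ are
\[
\alpha,\qquad\beta+r\alpha,\qquad\beta+(r+1)\alpha
\]
for some integer $r$. One of $r$ and $r+1$ is even, so $\sigma$ fixes an edge $D\subseteq N$ through $C$. By Claim 2, $D$ meets $B$. Hence $D\subseteq B$ and $C\subseteq A\cap B=F$, a contradiction.

\smallskip
\emph{Case 2.} Suppose $A$ contains three vertices. Then each of the three faces containing $A$ has exactly one ordinary vertex in $A$, and each vertex $F\subseteq A$ is ordinary for exactly one of them. By Claim 2, there are six weights at $F$. One of them, say $\beta$, has multiplicity $2a$, and the other five have multiplicity $a$.

Let $\mu$ be one of these five. By Lemma~\ref{lem:three}, some plane contains $\mu$ and exactly one other weight. By Claim 1, this other weight is $\beta$. So the edge of $\beta$ lies in five distinct faces, contrary to Lemma~\ref{lem:three}.

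\smallskip
This completes the proof of Theorem~\ref{thm:A}. Corollary~\ref{cor:B} follows, since $\chi(M)$ is the sum of the Euler characteristics of the fixed-point components of $\gT^5$, and this is a non-empty sum of positive numbers. \qed

\section{Three-tori in positive sectional curvature}\label{sec:sec}

We begin with a special case of the Pontryagin class argument in \cite{NW}, and we include the proof.

\begin{lemma}[Nienhaus--Wulle]\label{lem:p1}
Let a circle $\gS$ act on a positively curved manifold $N$, and let $B$ be a component of $N^{\gS}$. Let $A$ be an invariant, totally geodesic submanifold with normal bundle $\nu$ and with $\dim A\le\dim B$. Suppose that $A$ and $B$ meet transversely and that $F=A\cap B$ has dimension at least four. If $p_1(\nu|_F)=0$ in $H^4(F)$, then $A^{\gS}=F$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:CL}, the map $H^4_{\gS}(A)\to H^4_{\gS}(F)$ is injective. Since $\gS$ acts trivially on $\nu|_F$, the equivariant first Pontryagin class of $\nu$ vanishes. At a point $q\in A^{\gS}$, this class restricts to the sum of the squares of the weights of $\nu_q$. So $\gS$ acts trivially on $\nu_q$, and the component $B'$ of $N^{\gS}$ through $q$ satisfies
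\[
\dim B'\ge\dim N-\dim A\ge\dim N-\dim B.
\]
By Theorem~\ref{thm:CL}, $B'=B$. Hence $q\in F$.
\end{proof}

\subsection{Equivariant classes of square zero}
The main step in the proof of Theorem~\ref{thm:C} is the following.

\begin{proposition}\label{pro:square}
Let $\gT=\gT^4$ act effectively on a positively curved manifold $M$, and let $h\in\{2,3\}$. Let $F$ be a fixed-point component of a three-dimensional subtorus with $\dim F>h$ and $\dim F\equiv h\bmod2$. Then every $\xi\in H^h_{\gT}(F)$ with $\xi^2=0$ restricts to zero in $H^h_{\gT}(F^{\gT})$.
\end{proposition}

\begin{proof}
Let $(M,F,\xi)$ be a counterexample with $\dim M$ minimal. A counterexample lifts to the universal cover, so we may assume that $M$ is orientable. Call a component $Q$ of $F^{\gT}$ \emph{active} if $\xi|_Q\ne0$, and fix an active component $P$.

Let $x\in H^h(F)$ be the image of $\xi$. Since $H^1(F)=0$, the kernel of $H^h_{\gT}(F)\to H^h(F)$ is $H^h(B\gT)$, which contains no non-zero class of square zero. So $x\ne0$ and $x^2=0$, and $F$ is not standard. By Theorem~\ref{thm:known}, $F$ has the cohomology of $\Sph^h\times\HP^m$ with $m\ge1$, and $\gT$ acts non-trivially on $F$. Thus $F=M_{\Q\lambda}$ for a weight $\lambda$ at $P$.

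Choose a splitting $(A,B,N)$ at $F$, and let $\nu$ be the normal bundle of $A$ in $N$. Since $\dim F\ge h+4$, Lemma~\ref{lem:split} b) shows that $\xi$ extends to a class in $H^h_{\gT}(A)$ of square zero. We denote it by $\xi$ as well.

\medskip\noindent
{\bf Step 1.} Every active component $Q$ has dimension $h$, and $\xi|_Q\in H^h(Q)$.
\medskip

By Theorem~\ref{thm:known} a), $Q$ is standard. If $h=2$, then $\xi^2=0$ implies that $\xi|_Q$ is a non-zero element of $H^2(Q)$ of square zero. So $\dim Q=2$.

If $h=3$, then $Q$ is a rational sphere of dimension one or three. Suppose $Q$ is a circle. Let $\mu$ be a weight at $Q$ tangent to $A$, and let $Y\subseteq A$ be the fixed-point component of $\gK=(\ker\mu)_0$ containing $Q$. Since $H^1(Y)=0$, the K\"unneth formula gives $H^3_{\gT}(Y)=H^3_{\gT/\gK}(Y)$. Therefore $\xi|_Q\in H^1(Q)\otimes\Q\mu$. This holds for two linearly independent choices of $\mu$, one tangent and one normal to $F$. Hence $\xi|_Q=0$, a contradiction.

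\medskip\noindent
{\bf Step 2.} Let $Q$ be active. Any four independent weights at $Q$, one of which is tangent to $A$, form a basis of $\Lambda$.
\medskip

Suppose not. Let $M'\subseteq M^\Gamma$ be the reduction defined by the four weights, and let $\mu$ be one of them that is tangent to $A$. The group $(\ker\mu)/\Gamma$ is a three-dimensional subtorus of $\gT/\Gamma$. Its fixed-point component $F'$ at $Q$ in $M'$ satisfies $Q\subsetneq F'\subseteq A$. By Step 1, $\dim F'>h$ and $\dim F'\equiv h\bmod2$. Since $H^*_{\gT}(F')=H^*_{\gT/\Gamma}(F')$, the triple $(M',F',\xi|_{F'})$ is a smaller counterexample.

\medskip\noindent
{\bf Step 3.} We have $p_1(\nu|_F)=0$.
\medskip

Choose independent weights $\lambda,\alpha,\beta,\gamma$ at $P$ with $\alpha$ tangent to $A$ and $\beta$ tangent to $B$. They form a basis of $\Lambda$ by Step 2. Let $\gL$, $\gS$, and $\gR$ be the circles dual to $\lambda$, $\alpha$, and $\beta$. Again by Step 2, each weight of $\nu$ at $P$ has the form $\pm(\beta+s\lambda)$ with $s\in\Z$. We give $\nu$ the complex structure for which $\gR$ acts by scalar multiplication. Then $\ker\lambda$ acts on all of $\nu|_F$ through $\beta$.

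So at any active component $Q$, the weights of $\nu$, listed with multiplicity, have the form $\beta+s_j(Q)\lambda$ with integers $s_1(Q),\dots,s_b(Q)$. If $s_i(Q)\ne s_j(Q)$, we apply Step 2 to these two weights, a weight tangent to $A$ and normal to $F$, and a fourth independent weight. This gives $|s_i(Q)-s_j(Q)|=1$. The integers $s_j(Q)$ are therefore determined up to order by their sum.

By Step 1 and Lemma~\ref{lem:second}, applied to the action of $\gL$ on $F$, there is an active component $P'\ne P$. Choose points $p\in P$ and $p'\in P'$. The group $H^2_{\gL}(F)$ is spanned by $\lambda$ and, if $h=2$, by $\xi$. The class $\xi$ restricts to zero at every fixed point. Hence the equivariant first Chern class of $\nu|_F$ has the same restriction to $p$ and $p'$, that is, $\sum s_j(P)=\sum s_j(P')$. It follows that $\sum s_j(P)^2=\sum s_j(P')^2$. So the equivariant first Pontryagin class $\pi\in H^4_{\gL}(F)$ of $\nu|_F$ also has the same restriction to $p$ and $p'$.

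If $p_1(\nu|_F)\ne0$, then this class and $x$ generate the ring $H^*(F)$. By the Gysin sequence, $\pi$, $\xi$, and $\lambda$ then generate $H^*_{\gL}(F)$. So every equivariant class has the same restriction to $p$ and $p'$. This contradicts the localization theorem and proves Step 3.

\medskip
Since $B$ is a component of $N^{\gS}$, Lemma~\ref{lem:p1} now gives $A^{\gS}=F$. On the other hand, the top class of $F$ is a product of classes of lower degree, so it extends to $H^*_{\gS}(A)$ by Lemma~\ref{lem:split} b). This contradicts Lemma~\ref{lem:second}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}}
By Theorem~\ref{thm:known} a) and b), we only have to rule out that a three-torus $\gH\subseteq\gT^5$ has a fixed-point component $F$ with the cohomology of $\Sph^h\times\HP^m$, where $h\in\{2,3\}$ and $m\ge1$. Let $x\in H^h(F)$ and $u\in H^4(F)$ be generators. We claim that there is a circle $\gL\subseteq\gT^5/\gH$ such that the Serre spectral sequence for $H^*_{\gL}(F)$ degenerates and $x$ has a lift $\xi\in H^h_{\gL}(F)$ with $\xi^2=0$.

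If $h=2$, the spectral sequence degenerates for every torus, and $\gT^5/\gH$ has a fixed point in $F$. Choose a lift $\xi\in H^2_{\gT^5/\gH}(F)$ of $x$ that vanishes at this point. Since $x^2=0$, we have $\xi^2=\ell\xi+q$ with $\ell\in H^2(B(\gT^5/\gH))$ and $q\in H^4(B(\gT^5/\gH))$. Restricting to the fixed point shows that $q=0$. We take $\gL$ to be a circle on which $\ell$ vanishes.

If $h=3$, we use Theorem~\ref{thm:rank} to choose a circle $\gL$ with a fixed point in $F$. Then $H^*(B\gL)$ injects into $H^*_{\gL}(F)$, so $x$ survives in the spectral sequence. The only differential that can be non-zero on $u$ is $d_2u=\kappa xt$ with $\kappa\in\Q$. The equation $0=d_2(u^{m+1})=(m+1)\kappa\,u^mxt$ shows that $\kappa=0$. So the spectral sequence degenerates. Any lift $\xi$ of $x$ has square zero, since its degree is odd.

In both cases, $H^*_{\gL}(F)$ is a free module over $\Q[t]$. By the localization theorem, $\xi$ restricts non-trivially to $F^{\gL}$. The preimage of $\gL$ in $\gT^5$ is a four-torus, and the pullback of $\xi$ contradicts Proposition~\ref{pro:square}. This proves Theorem~\ref{thm:C}. Corollary~\ref{cor:D} follows from it and Theorem~\ref{thm:known} c). \qed

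\subsection{Proof of Theorem~\ref{thm:E}}
Let $F$ be the given component, and put $f=\dim F$. It is orientable, and hence simply connected by Synge's theorem. By the solution of the Poincar\'e conjecture, it suffices to show that $F$ is a $\Z_p$-homology sphere for every prime $p$. This is automatic for $f\le4$, so assume $f\ge6$.

By Lemma~\ref{lem:split} a), there is a plane in which the weights at $F$ lie on exactly two lines. Let $\alpha$ and $\beta$ be the longest weights on these lines. Put $\gH=\ker\alpha\cap\ker\beta$, and let $N$ be the fixed-point component of $\gH$ containing $F$. The only weights tangent to $N$ are $\alpha$ and $\beta$, and they form a basis of the character lattice of $\gT^3/\gH$. We order them so that their multiplicities satisfy $a\le b$.

Let $\gS$ and $\gR$ be the circles dual to $\alpha$ and $\beta$, and let $A\subseteq N^{\gR}$ and $B\subseteq N^{\gS}$ be the components containing $F$. By Theorem~\ref{thm:CL}, $A\cap B=F$ and the inclusion $F\to A$ is $f$-connected. In particular, $A$ is simply connected. Since $H^4(F)=0$, Lemma~\ref{lem:p1} gives $A^{\gS}=F$.

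For $1\ne g\in\gS$, each component of $A^g$ has even dimension, so it meets $A^{\gS}=F$ by Theorem~\ref{thm:rank}. As $\gS$ acts by scalar multiplication on the normal bundle $V$ of $F$ in $A$, it follows that $A^g=F$. Thus $\gS$ acts freely on $A\setminus F$. The quotient by $\gS$ of the complement of an invariant open tubular neighborhood of $F$ is a compact manifold $X$, and its boundary is the projective bundle $\mathbb P(V)$.

Suppose $F$ is not a $\Z_p$-homology sphere. By Poincar\'e duality, a generator $\omega$ of $H^f(F;\Z_p)$ is a product of two classes of lower degree. So it extends to a class $\bar\omega\in H^f_{\gS}(A;\Z_p)$. The class $\bar\omega\,t^{a-1}$ defines a cohomology class on $X$, and it evaluates non-trivially on the fundamental class of $\partial X=\mathbb P(V)$. This is impossible. \qed

\end{document}
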